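# Radon transforms with fractal kernels: Commutators and smoothing

Claude

*Autonomous unpublished manuscript*

**Contents**

0. Introduction

Part 1. Background and preliminaries: 1. Diffuse measures. 2. Sublevel sets. 3. Products of fractal variables.

Part 2. Geometric theory: 4. The commutator condition. 5. Long brackets. 6. Abelian factors.

Part 3. Analytic theory: 7. Statements. 8. A commutator inequality. 9. The main estimate. 10. The smoothing property. 11. Maximal and singular operators. 12. Complements and remarks.

## 0. Introduction

This paper determines when a generalized Radon transform remains smoothing after its smooth density is replaced by an arbitrary fractal measure. Let $\gamma(x,t)=\gamma_t(x)$ be a $C^\infty$ map from a neighborhood of $(x_0,0)\in\mathbb R^n\times\mathbb R^k$ to $\mathbb R^n$, with $\gamma_0(x)\equiv x$. We study
$$Tf(x)=\int K(x,t)\,f(\gamma_t(x))\,d\nu(t), \tag{0.1}$$
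where $K$ is a smooth cutoff and $\nu$ is a measure.

For $d\nu=dt$, Christ, Nagel, Stein and Wainger [8] proved that $T$ gains a positive number of Sobolev derivatives exactly when a certain Lie algebra $\mathfrak g$ of vector fields, attached to $\gamma$, spans the tangent space. This is their curvature condition $(\mathcal C)$. For singular $\nu$ the customary substitute for smoothness is decay of the Fourier transform, as in [10]. When $\gamma_t(x)=x+t$ such decay is indispensable, and the Cantor measure gives no gain.

We shall see that this need is caused by commutativity. For example,
$$Tf(x)=\int f\big(x+t(1+x^2)\big)\,d\nu(t)$$
is locally smoothing for *every* measure $\nu$ with small support such that $\nu(J)\le A|J|^\kappa$ for all intervals $J$, however small $\kappa>0$ may be.

*The commutator condition.* The relevant hypothesis is

$(\mathcal D)$ the derived algebra $[\mathfrak g,\mathfrak g]$ spans the tangent space at $x_0$.

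Our results hold for a class of measures which we call diffuse. For $k=1$ it consists of all measures satisfying a Frostman bound with a positive exponent. For general $k$ it contains products of such measures, and all Frostman measures of exponent greater than $k-1$. In outline, the results are these.

(i) Under $(\mathcal D)$, the operator $T$ is smoothing for every diffuse measure (Theorem 7.1).

(ii) For real analytic $\gamma$, condition $(\mathcal D)$ is necessary for this (Theorem 7.2).

(iii) Under $(\mathcal D)$, the maximal and singular Radon transforms formed from the dilates of a diffuse measure by factors $r_j$ are bounded on $L^p$, $1<p<\infty$, provided that boundedly many $r_j$ lie in each interval $[r^2,r]$. This restriction on the scales is sharp (Theorems 7.3 and 7.4).

It follows that random compositions of the $\gamma_t$ have smooth transition densities, and that a parameter set of dimension greater than $k-1$ produces orbits with interior.

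*Background.* The closest earlier results concern Lie groups. Bourgain and Gamburd [5] deduced spectral gaps in $SU(2)$ from sum-product estimates, and their method was developed in [6] and [14]. Benoist and de Saxcé [2] proved that on a perfect Lie group a Frostman measure of nearly full dimension has smooth convolution powers. He and de Saxcé [12] proved a product theorem for such groups. These arguments use a finite-dimensional group, whereas $\mathfrak g$ is typically infinite-dimensional. For random volume-preserving diffeomorphisms, DeWitt and Dolgopyat [9] obtain an essential spectral gap from an expansion hypothesis. We assume neither expansion nor an invariant volume.

The theory of [8] has also been extended to analytic families without curvature [18], and in the plane to Lipschitz families of lines [13], [15], [17]. Those works keep a smooth density in $t$. Our theorems concern roughness in $t$ only. They do not bear on the conjectures of Zygmund and Stein for Lipschitz vector fields in dimensions three and higher.

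*Methods used.* The proof in [8] shows that a long composition of the $\gamma_t$ has a density, by a change of variables in $t$. This is unavailable for a fractal measure. We use three other tools.

The first is an inequality for unitary representations (§8). It bounds a product of averaging operators by the average of an iterated commutator. It is a noncommutative form of Weyl differencing. The use of commutators to reach small scales is familiar from the Solovay–Kitaev algorithm and from [5].

The second is a choice of scales. We make the commutator so close to the identity that it acts at frequency $\lambda$ as a pseudodifferential operator, whose symbol is a multilinear exponential sum. A Frostman measure can look atomic over long ranges of scales, so the size of the commutator has to be adjusted by additional brackets.

The third is Bourgain's theorem on the Fourier decay of products of fractal variables [3], used in the manner of Bourgain and Dyatlov [4]. It is the only deep result that we quote.

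*Organization of the paper.* Part 1 collects the facts about measures. Part 2 studies $(\mathcal D)$. Part 3 contains the precise statements and their proofs.

## Part 1. Background and preliminaries

## 1. Diffuse measures

Write $t=(t^1,\dots,t^k)$. The half-open cubes of the grid $\delta\mathbb Z^k$ are called $\delta$-cubes. An *$l$-column* is the union of all $\delta$-cubes that meet a given line parallel to the $l$-th axis.

*Definition* 1.1. Let $0<\kappa\le1\le A$. A positive measure $\mu$ on $[-1,1]^k$, of mass at most one, is *$(\kappa,A)$-diffuse* if for every $\delta>0$ and every $l$,
$$\sum_{\mathcal S}\ \max_{Q\subset \mathcal S}\mu(Q)\le A\delta^\kappa. \tag{1.1}$$
Here $\mathcal S$ runs over the $l$-columns and $Q$ over the $\delta$-cubes.

For $k=1$ this is the Frostman condition. For any $k$, it holds with some $A$ if $\mu(B(t,r))\le Cr^{k-1+\kappa}$ for all balls. Restrictions and products of $(\kappa,A)$-diffuse measures are $(\kappa,A)$-diffuse. The image of such a measure under $t\mapsto rt$, with $r\le1$, is $(\kappa,Ar^{-\kappa})$-diffuse.

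The next lemma cuts $\mu$ into pieces that are spread out at their own scale. Throughout the paper,
$$B=14/\kappa .$$

**Lemma 1.2.** *Let $\mu$ be $(\kappa,A)$-diffuse, let $0<R\le\min(1/6,1/A)$, and fix $l$. There are finitely many disjoint Borel sets $E$ of positive measure, called cells, whose union omits mass at most $2R$. Each cell has a dyadic size $r=r(E)\in[R^B,R]$ such that:*

(a) *two points of $E$ differ by at most $r$ in the $l$-th coordinate, and by at most $Rr$ in each other coordinate;*

(b) *$\mu(E\cap\{t^l\in J\})\le4(|J|/r)^{\kappa/2}\mu(E)$ for every interval $J$ with $|J|\ge Rr$.*

*Proof.* Choose a dyadic $\delta\in[R^B,2R^B)$, so that $\delta^{\kappa/2}<R^6$. Discard the $l$-columns $\mathcal S$ with
$$\mu(\mathcal S)\le R^2\delta^{-\kappa}\max_{Q\subset\mathcal S}\mu(Q).$$
By (1.1) their total mass is at most $R$. On each remaining column normalize $\mu$ to have mass one. Every $\delta$-cube then has mass at most $R^{-2}\delta^\kappa$.

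We remove cells from this column one at a time. Let $\mu'$ be the part not yet removed. If its mass is less than $R$, stop. Otherwise choose a dyadic interval $I$ which maximizes
$$|I|^{-\kappa/2}\mu'\{t^l\in I\}\qquad\text{subject to }\delta\le|I|\le R.$$
Remove as a cell the remaining points with $t^l\in I$, and put $r=|I|$. The process ends after finitely many steps.

Testing on the longest admissible intervals shows that the maximum is at least $R^2/6\ge R^3$. For $|I|\le\delta/R$ the quantity is at most $R^{-3}\delta^{\kappa/2}<R^3$. Hence $r>\delta/R$, which gives (a) and $r\ge R^B$.

An interval $J$ with $Rr\le|J|\le r$ is covered by two admissible dyadic intervals of length less than $2|J|$. So (b) follows from maximality. For $|J|>r$ it is trivial. □

## 2. Sublevel sets

**Lemma 2.1.** *Let $\mu$ be $(\kappa,A)$-diffuse, and let $G$ be smooth on a cube containing a fixed neighborhood of $\operatorname{supp}\mu$. Suppose that $|\partial^\beta G|\ge c_0>0$ on $\operatorname{supp}\mu$. Then*
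$$\mu\{|G|<\rho\}\le CA\rho^{c}\qquad(\rho>0).$$
*Here $c>0$ depends only on $\kappa$ and $|\beta|$. The constant $C$ depends also on $c_0$, the neighborhood, and the $C^{|\beta|+1}$ norm of $G$.*

*Proof.* We may suppose that $\rho$ is small. Put $\rho_j=\rho^{(\kappa/4)^j}$. Let $G=G_0,G_1,\dots,G_{|\beta|}=\partial^\beta G$ be obtained by taking one derivative at a time. A point of $\operatorname{supp}\mu$ where $|G|<\rho$ belongs to one of the sets
$$E_j=\{|G_j|<\rho_j,\ |G_{j+1}|\ge\rho_{j+1}\},\qquad 0\le j<|\beta|.$$

Suppose that $G_{j+1}=\partial_lG_j$, and consider an $l$-column of $\rho_j$-cubes. In a cube that meets $E_j$, the central line of the column satisfies $|G_j|\le C\rho_j$ and $|\partial_lG_j|\ge\rho_{j+1}/2$. Cut that line into intervals whose length is a small multiple of $\rho_{j+1}$. In each of them, these two inequalities confine the variable to an interval of length $O(\rho_j/\rho_{j+1})$.

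Thus $E_j$ meets $O(\rho_{j+1}^{-2})$ cubes of each column. By (1.1),
$$\mu(E_j)\le CA\rho_j^\kappa\rho_{j+1}^{-2}=CA\rho_j^{\kappa/2}.\qquad\square$$

## 3. Products of fractal variables

The following theorem is due to Bourgain [3, Theorem 7]. The version for distinct measures is contained in [4, Proposition 3.2].

**Theorem 3.1.** *For each $\kappa'>0$ there are an integer $s\geq1$ and $\varepsilon>0$ with the following property. If $\nu_1,\dots,\nu_s$ are positive measures on $[1/2,2]$ and $\nu_i(J)\le C_0|J|^{\kappa'}$ for all intervals $J$, then*
$$\Big|\int e^{i\Lambda x_1\cdots x_s}\,d\nu_1\cdots d\nu_s\Big|\le C(C_0,\kappa')\,|\Lambda|^{-\varepsilon}\qquad(|\Lambda|\ge1).$$

From now on $s$ is the integer that corresponds to $\kappa'=\kappa/2$.

**Corollary 3.2.** *Let $0<R\le1$. Let $\sigma_0,\dots,\sigma_{s-1}$ be independent random variables in $[-1,1]$ such that $\mathbb P(\sigma_i\in J)\le4|J|^{\kappa/2}$ whenever $|J|\ge R$. Then for some $c=c(\kappa)>0$,*
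$$|\mathbb E\,e^{i\Lambda\sigma_0\cdots\sigma_{s-1}}|\le C(|\Lambda|^{-c}+R|\Lambda|)\qquad(|\Lambda|\ge2).$$

*Proof.* Add to each $\sigma_i$ an independent variable, uniform on $[-R,R]$. This changes the expectation by $O(R|\Lambda|)$, and makes the hypothesis valid for all intervals.

The event that some $|\sigma_i|$ is less than $2|\Lambda|^{-1/(2s)}$ has probability $O(|\Lambda|^{-\kappa/(4s)})$. Divide its complement into $O(\log^s|\Lambda|)$ pieces, according to the signs and dyadic sizes of the $\sigma_i$. After rescaling, Theorem 3.1 applies to each piece, with a frequency of modulus at least $|\Lambda|^{1/2}$. □

## Part 2. Geometric theory

## 4. The commutator condition

Replace $\gamma_t(x)$ by $x+\chi_0(x)(\gamma_t(x)-x)$, where $\chi_0\in C_0^\infty$ equals one near $x_0$. Then for small $t$, each $\gamma_t$ is a diffeomorphism of $\mathbb R^n$ equal to the identity outside a fixed ball. Nothing has changed near $x_0$.

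Define vector fields
$$Y^l_t(x)=\frac{\partial}{\partial\tau^l}\gamma_{t+\tau}\gamma_t^{-1}(x)\Big|_{\tau=0},\qquad Y^l_\alpha=\partial_t^\alpha Y_t^l\big|_{t=0}.$$
Let $\mathfrak g$ be the Lie algebra over $\mathbb R$ generated by the $Y^l_\alpha$. For a subspace $\mathfrak a\subset\mathfrak g$, let $\mathfrak a(x_0)$ be the space of values of its elements at $x_0$. By [8, Proposition 9.6], condition $(\mathcal C)$ says that $\mathfrak g(x_0)=\mathbb R^n$.

*Definition* 4.1. The family $\gamma$ satisfies $(\mathcal D)$ at $x_0$ if $[\mathfrak g,\mathfrak g](x_0)=\mathbb R^n$.

This condition does not depend on the coordinates in $\mathbb R^n$, and it implies $(\mathcal C)$.

*Example* 4.2. Let $n=k=1$ and $\gamma_t(x)=x+tv(x)$. The first two generators are $v\,\partial_x$ and $-vv'\,\partial_x$. Their bracket is $-v^2v''\,\partial_x$. Hence $(\mathcal D)$ holds wherever $vv''\ne0$.

*Example* 4.3. Let $\gamma_t(x)=g(t)x$ on a homogeneous space of a Lie group $G$. Suppose that the Taylor coefficients of the logarithmic derivatives of $g$ generate the Lie algebra of $G$. Then $(\mathcal D)$ holds if $G$ is perfect, for instance semisimple. It also holds for the affine group acting on the line.

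*Example* 4.4. Condition $(\mathcal D)$ never holds for translations of $\mathbb R^n$ or of a nilpotent Lie group, although $(\mathcal C)$ often does.

## 5. Long brackets

Put $\mathfrak g_1=\mathfrak g$ and $\mathfrak g_{m+1}=[\mathfrak g,\mathfrak g_m]$.

**Lemma 5.1.** *Under $(\mathcal D)$, one has $\mathfrak g_m(x_0)=\mathbb R^n$ for every $m$.*

*Proof.* Let $\mathfrak h$ be the subalgebra of fields in $\mathfrak g$ that vanish at $x_0$. By $(\mathcal D)$, $\mathfrak g=\mathfrak h+\mathfrak g_2$. If $\mathfrak g=\mathfrak h+\mathfrak g_m$, then
$$\mathfrak g_2=[\mathfrak h+\mathfrak g_m,\mathfrak h+\mathfrak g_m]\subset\mathfrak h+\mathfrak g_{m+1},$$
so that $\mathfrak g=\mathfrak h+\mathfrak g_{m+1}$. The lemma follows by induction. □

For $\mathbf t=(t_0,\dots,t_q)$ and $\mathbf u=(u_1,\dots,u_q)$, with entries in $\mathbb R^k$, consider the push-forward
$$F^l(y;\mathbf t,\mathbf u)=\Big(\big(\gamma_{t_q}\gamma_{u_q}^{-1}\cdots\gamma_{t_1}\gamma_{u_1}^{-1}\big)_*Y^l_{t_0}\Big)(y). \tag{5.1}$$

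**Proposition 5.2.** *Assume $(\mathcal D)$. Given $\theta\in S^{n-1}$ and $m\ge1$, there are $q\ge m$, an index $l_0$, and multi-indices $\alpha_0,\dots,\alpha_q$, with $\alpha_i\ne0$ for $i\ge1$, such that*
$$\theta\cdot\partial_{t_0}^{\alpha_0}\cdots\partial_{t_q}^{\alpha_q}F^{l_0}(x_0;0,0)\ne0. \tag{5.2}$$

*Proof.* Let $\Gamma(t)=(\gamma_t)_*$, acting on vector fields, and put $D_\alpha=\partial_t^\alpha\Gamma(0)$. The left side of (5.2) equals
$$\theta\cdot\big(D_{\alpha_q}\cdots D_{\alpha_1}Y^{l_0}_{\alpha_0}\big)(x_0).$$
We have $\partial_l\Gamma=-(\operatorname{ad}Y_t^l)\Gamma$. Therefore $\operatorname{ad}Y_t^l=-(\partial_l\Gamma)\Gamma^{-1}$ as formal power series. Since $\Gamma(0)$ is the identity, each $\operatorname{ad}Y^l_\alpha$ is a linear combination of nonempty products of operators $D_\beta$ with $\beta\ne0$.

The space $\mathfrak g_{m+1}$ is spanned by right-nested brackets of at least $m+1$ generators. Hence it lies in the span of the fields $D_{\alpha_q}\cdots D_{\alpha_1}Y^{l_0}_{\alpha_0}$ with $q\ge m$ and $\alpha_1,\dots,\alpha_q\neq0$. Now apply Lemma 5.1. □

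## 6. Abelian factors

In the analytic case, the gap between $(\mathcal C)$ and $(\mathcal D)$ has a simple description.

**Proposition 6.1.** *Suppose that $\gamma$ is real analytic, and satisfies $(\mathcal C)$ but not $(\mathcal D)$ at $x_0$. Then there are analytic functions $\phi$ and $g$, with $d\phi(x_0)\ne0$ and $g$ nonconstant, such that near $(x_0,0)$*
$$\phi(\gamma_t(x))=\phi(x)+g(t). \tag{6.1}$$

*Proof.* Choose $\theta\ne0$ annihilating $\mathfrak g_2(x_0)$, and put $\ell(X)=\theta\cdot X(x_0)$. Choose $X_1,\dots,X_n\in\mathfrak g$ independent at $x_0$. Define an analytic one-form $\omega$ near $x_0$ by $\omega(X_i)\equiv\ell(X_i)$.

For $X\in\mathfrak g$ put $e_X=\omega(X)-\ell(X)$. All these functions vanish at $x_0$, and $e_{X_i}\equiv0$. Because $\ell$ annihilates brackets,
$$d\omega(X,X')=Xe_{X'}-X'e_X-e_{[X,X']}.$$

Suppose that every $e_X$ is $O(|x-x_0|^m)$. Taking $X=X_i$ and $X'=X_j$, we find that $d\omega=O(|x-x_0|^m)$. It follows that
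$$X_ie_X=d\omega(X_i,X)+e_{[X_i,X]}=O(|x-x_0|^m)$$
for all $i$, so that $e_X=O(|x-x_0|^{m+1})$. By induction and analyticity, every $e_X$ vanishes identically. Hence $\omega=d\phi$ for some $\phi$.

Each $Y^l_\alpha\phi$ is constant, so $Y_t^l\phi$ depends only on $t$. Since $\partial_{t^l}\,\phi(\gamma_tx)=(Y_t^l\phi)(\gamma_tx)$, this gives (6.1). Finally, $\ell$ is nonzero and annihilates brackets. It is therefore nonzero on some generator, and so $g$ is not constant. □

## Part 3. Analytic theory

## 7. Statements

Let $H^\sigma$ denote the $L^2$ Sobolev space on $\mathbb R^n$.

**Theorem 7.1.** *Suppose that $\gamma$ satisfies $(\mathcal D)$ at $x_0$, and let $0<\kappa\le1$. There are $\varepsilon>0$ and a neighborhood $U$ of $(x_0,0)$ with the following property. Let $K\in C_0^\infty(U)$, and let $\nu$ be a complex measure such that $|\nu|$ is $(\kappa,A)$-diffuse. Then the operator (0.1) satisfies*
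$$\|Tf\|_{H^{\sigma+\varepsilon}}\le CA\,\|f\|_{H^\sigma}$$
*for every real $\sigma$. The constant $C$ depends only on $\gamma,\kappa,K,\sigma$.*

**Theorem 7.2.** *Suppose that $\gamma$ is real analytic and does not satisfy $(\mathcal D)$ at $x_0$. There are a neighborhood $V$ of $(x_0,0)$ and a positive continuous function $b$ with the following property. If $d\nu=b(t)\,dt$, $0\le K\in C_0^\infty(V)$ and $K(x_0,0)>0$, then $T$ does not map $H^\sigma$ to $H^{\sigma+\varepsilon}$ for any $\sigma$ and any $\varepsilon>0$.*

Now let $0<r_j\le1/2$, let $\psi\ge0$ be a smooth cutoff with $\psi(x_0)>0$, and let $\mu$ be a probability measure. Let $\nu_j$ be complex measures with $|\nu_j|\le\mu$ and $\int d\nu_j=0$. Put
$$A_jf(x)=\psi(x)\int f(\gamma(x,r_jt))\,d\mu(t),\qquad T_jf(x)=\psi(x)\int f(\gamma(x,r_jt))\,d\nu_j(t).$$

**Theorem 7.3.** *Suppose that $\gamma$ satisfies $(\mathcal D)$ at $x_0$ and that $\mu$ is $(\kappa,A)$-diffuse. Suppose that $\psi$ and $\mu$ are supported sufficiently near $x_0$ and $0$, in terms of $\gamma$ and $\kappa$, and that*
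$$\sup_{0<r<1}\#\{j:r^2\le r_j\le r\}<\infty. \tag{7.1}$$
*Then $f\mapsto\sup_j|A_jf|$ and $\sum_jT_j$ are bounded on $L^p$ for $1<p<\infty$. In particular, $A_jf\to\psi f$ almost everywhere for $f\in L^p$.*

**Theorem 7.4.** *Let $k=1$ and $\partial_t\gamma(x_0,0)\ne0$. Suppose that $r_{j+1}\le r_j/2$ and that (7.1) fails. Then there is a diffuse probability measure $\mu$, supported as near $0$ as we wish, for which $\sup_j|A_jf|$ is unbounded on every $L^p$ with $p<\infty$. If $\gamma_t(x)=x+t$, the same is true for every sequence $r_j\to0$.*

## 8. A commutator inequality

Let $\pi$ be a unitary representation of a group. For $0\le j\le M$, let $\mu_j$ be a positive measure of mass at most one, let $t\mapsto a_j(t)$ be a map into the group with $\pi(a_j(t))$ strongly continuous in $t$, and put
$$S_j=\int w_j(t)\,\pi(a_j(t))\,d\mu_j(t),\qquad|w_j|\le1.$$

Call some of the indices *active*, namely $0$ and $m\ge1$ others. For each active $j$, suppose that $\mu_j$ is carried by finitely many disjoint cells $E$ of positive measure.

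We now choose parameters independently for the different indices. For inactive $j$, choose $t_j$ according to $\mu_j$. For active $j$, choose a cell $E$ with weight $\mu_j(E)$, and then two independent points $t_j,t_j'$ according to $\mu_j|_E/\mu_j(E)$. We write $\mathbb E$ and $\mathbb P$ for the resulting integral and measure. The total mass may be less than one.

Abbreviate $a_j=a_j(t_j)$ and $a_j'=a_j(t_j')$. Define $c_0=(a_0')^{-1}a_0$, and for $j\ge1$,
$$c_j=\begin{cases}a_j^{-1}c_{j-1}a_j&\text{if } j\text{ is inactive},\\[2pt]\big((a_j')^{-1}c_{j-1}a_j'\big)^{-1}\big(a_j^{-1}c_{j-1}a_j\big)&\text{if } j\text{ is active}.\end{cases} \tag{8.1}$$

**Lemma 8.1.** *If $\|f\|\le1$, then*
$$\|S_0S_1\cdots S_Mf\|^{2^{m+1}}\le\mathbb E\,\langle\pi(c_M)f,f\rangle .$$

*Proof.* We construct positive operators $H_j=\mathbb E_{\le j}[v_j\pi(c_j)]$. Here $\mathbb E_{\le j}$ is the integral over the first $j+1$ choices, the weights satisfy $|v_j|\le1$, and $v_j\equiv1$ as soon as one of $1,\dots,j$ is active.

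Let $S_E$ be the average of $w_0\pi(a_0)$ over the cell $E$, and put $H_0=\sum_E\mu_0(E)S_E^*S_E$. By the Cauchy–Schwarz inequality, $\|S_0g\|^2\le\langle H_0g,g\rangle$.

Given $H_{j-1}\ge0$, convexity of $g\mapsto\|H_{j-1}^{1/2}g\|^2$ gives
$$\langle H_{j-1}S_jg,S_jg\rangle\le\int\big\langle\pi(a_j)^{-1}H_{j-1}\pi(a_j)g,g\big\rangle\,d\mu_j. \tag{8.2}$$
If $j$ is inactive, let $H_j$ be the operator on the right of (8.2).

If $j$ is active, let $D_E$ be the average of $\pi(a_j^{-1}c_{j-1}a_j)$ over $t_j\in E$, with $c_{j-1}$ held fixed. Put
$$H_j=\mathbb E_{\le j-1}\sum_E\mu_j(E)\,D_E^*D_E=\mathbb E_{\le j}\,\pi(c_j).$$
The right side of (8.2) equals $\mathbb E_{\le j-1}\big[v_{j-1}\sum_E\mu_j(E)\langle D_Eg,g\rangle\big]$. By the Cauchy–Schwarz inequality it is at most $\langle H_jg,g\rangle^{1/2}\|g\|$.

Apply these inequalities in turn with $g=S_{j+1}\cdots S_Mf$, which has norm at most one. We obtain $\|S_0\cdots S_Mf\|^2\le\langle H_Mf,f\rangle^{2^{-m}}$. □

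## 9. The main estimate

Diffeomorphisms act unitarily on $L^2(\mathbb R^n)$ by
$$\pi(g)f=|\det Dg^{-1}|^{1/2}\,f\circ g^{-1}.$$

**Proposition 9.1.** *Assume $(\mathcal D)$ and fix $\kappa$. There are $a>0$, $\varepsilon>0$, and finitely many open cones covering $\mathbb R^n\setminus\{0\}$, such that the following holds. Let $\chi$ and $p$ be smooth functions with values in $[0,1]$. Suppose that $\chi$ is supported in $|x-x_0|<a$, and that $p$ is supported in one of the cones and in $1/2<|\eta|<2$. Let $\mu$ be $(\kappa,A)$-diffuse and supported in $|t|\le a$, and let*
$$S=\int w(t)\,\pi(\gamma_t^{-1})\,d\mu(t),\qquad|w|\le1.$$
*Then $\|S\,\chi\,p(D/\lambda)\|_{L^2\to L^2}\le CA\lambda^{-\varepsilon}$ for $\lambda\ge1$, with $C$ independent of $\mu$ and $w$.*

*Proof.* The letter $c$ denotes positive exponents that depend only on $\gamma$ and $\kappa$.

*Step 1. Parameters.* With $s$ as in §3, put
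$$R=\lambda^{-1/(Bs+1)},\qquad R'=R^{1/(10B)},\qquad h=\lceil10B(Bs+1)\rceil .$$
Then $\lambda(R')^h\le1$. Since $\|S\|\le1$, we may assume that $\lambda$ is large and that $A\le1/R'$.

For each direction apply Proposition 5.2, asking that $q\ge s+h$. By continuity and compactness we obtain $a>0$ and finitely many cones. To each cone are attached $q,l_0,\alpha_0,\dots,\alpha_q$ such that
$$|\theta\cdot\partial_{t_0}^{\alpha_0}\cdots\partial_{t_q}^{\alpha_q}F^{l_0}(y;\mathbf t,\mathbf u)|\ge c_0>0 \tag{9.1}$$
for all unit vectors $\theta$ in the cone, whenever $|y-x_0|$, $|t_i|$ and $|u_i|$ are at most $a$. Fix the cone containing $\operatorname{supp}p$. For $1\le i\le q$, choose $l_i$ so that the $l_i$-th entry of $\alpha_i$ is positive.

*Step 2. Splitting a long product.* Let $\|f_0\|_2=1$, and put $f_1=p(D/\lambda)f_0$ and $f=\chi f_1$. Hölder's inequality for the spectral measure of $S^*S$ gives
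$$\|Sf\|^{2q+1}\le\|S(S^*S)^qf\|. \tag{9.2}$$
From left to right, name the parameters of these $2q+1$ factors $t_0,u_1,t_1,\dots,u_q,t_q$.

Apply Lemma 1.2, in the direction $l_i$, to the measure governing $t_i$. Use the number $R$ for $0\le i<s$, and call these indices *fine*. Use $R'$ for $s\le i<s+h$, and call these indices *coarse*. The mass omitted by the cells contributes $O(R')$ to the right side of (9.2).

Sort the cells by size. The product becomes a sum of $O(\log^{s+h}\lambda)$ terms, in each of which all the cells for $t_i$ have the same size $r_i$. Fix one such term. Then
$$R^B\le r_i\le R\ \ (i\text{ fine}),\qquad R^{1/10}\le r_i\le R'\ \ (i\text{ coarse}).$$
Thus $\lambda r_0\cdots r_{s-1}\ge R^{-1}$, while $\lambda r_0\cdots r_{s+h-1}\le1$. Let $m$ be the first index for which $\lambda r_0\cdots r_m\le R^{-1/2}$. Then $m$ is coarse, and $\delta=r_0\cdots r_m$ satisfies
$$R^{-2/5}\le\lambda\delta\le R^{-1/2}\le\lambda^{1/4}. \tag{9.3}$$

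Apply Lemma 8.1 to this term, making the factors with parameters $t_0,\dots,t_m$ active. Write $t_i'=t_i+\tau_i$, and let $\mathbf c$ be the last element produced by (8.1). It now suffices to prove that
$$|\mathbb E\langle\pi(\mathbf c)f,f\rangle|\le CA\lambda^{-c}. \tag{9.4}$$

*Step 3. The shape of the commutator.* The displacement $\Phi(y)=\mathbf c(y)-y$ is a smooth function of $y$, $\mathbf t$, $\mathbf u$ and $\boldsymbol\tau=(\tau_0,\dots,\tau_m)$. By (8.1) it vanishes whenever one of the $\tau_i$ is zero. Taylor's formula therefore gives
$$\Phi(y)=\Psi(y;\mathbf t,\mathbf u,\boldsymbol\tau)[\tau_0,\dots,\tau_m], \tag{9.5}$$
where $\Psi$ is a smooth function whose values are multilinear maps into $\mathbb R^n$. In particular, $\Phi$ and each of its derivatives in $y$ are $O(\delta)$.

To compute $\Psi$ at $\boldsymbol\tau=0$, linearize in $\tau_0$. The first element in (8.1) is
$$\gamma_{t_0+\tau_0}\gamma_{t_0}^{-1}=\mathrm{id}+\sum_l\tau_0^lY^l_{t_0}+O(|\tau_0|^2).$$
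An inactive step applies $(\gamma_{u_i}^{-1})_*$ or $(\gamma_{t_i})_*$ to the linear term. An active step applies $(\gamma_{t_i})_*-(\gamma_{t_i+\tau_i})_*$. Hence, for a unit vector $\theta$,
$$\theta\cdot\Psi(y;\mathbf t,\mathbf u,0)[e_{l_0},\dots,e_{l_m}]=(-1)^mG(\mathbf t,\mathbf u), \tag{9.6}$$
where $e_l$ is the $l$-th coordinate vector and
$$G=\theta\cdot\frac{\partial^mF^{l_0}(y;\mathbf t,\mathbf u)}{\partial t_1^{l_1}\cdots\partial t_m^{l_m}}.$$

By the choice of the $l_i$, the expression in (9.1) is a derivative of $G$. The law of $(\mathbf t,\mathbf u)$ is dominated by a product of copies of $\mu$. So Lemma 2.1 gives
$$\mathbb P\{|G|<2(R')^{1/2}\}\le CA\lambda^{-c}, \tag{9.7}$$
uniformly for $y\in\operatorname{supp}\chi$ and $\theta$ in the cone.

*Step 4. Reduction to a symbol.* Changing variables and using $\|\Phi\|_{C^1}=O(\delta)$, we find
$$\langle\pi(\mathbf c)f,f\rangle=\int f(y)\,\overline{\chi(y)f_1(y+\Phi(y))}\,dy+O(\delta).$$
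Thus $\mathbb E\langle\pi(\mathbf c)f,f\rangle=\langle f,\mathfrak s(y,D)f_0\rangle+O(\delta)$, where
$$\mathfrak s(y,\eta)=\chi(y)\,p(\eta/\lambda)\,\mathbb E\,e^{i\eta\cdot\Phi(y)}.$$
By (9.3),
$$|\partial_y^\alpha\partial_\eta^\beta\mathfrak s|\le C_{\alpha\beta}\,\lambda^{|\alpha|/4-3|\beta|/4}.$$

The symbol $\mathfrak s(\lambda^{-1/2}y,\lambda^{1/2}\eta)$ defines a unitarily equivalent operator, and its derivatives of positive order are $O(\lambda^{-1/4})$. The Calderón–Vaillancourt theorem [7] bounds the norm of an operator by the sup norms of its symbol and of finitely many derivatives. Hence
$$\|\mathfrak s(y,D)\|\le C\sup|\mathfrak s|+C\lambda^{-1/4}.$$
It remains to show that $\sup|\mathfrak s|\le CA\lambda^{-c}$.

*Step 5. The exponential sum.* Fix $(y,\eta)\in\operatorname{supp}\mathfrak s$ and put $\theta=\eta/|\eta|$. Condition on all the cells, and on all parameters except the pairs $(t_i,t_i')$ with $i$ fine. The variables
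$$\sigma_i=\tau_i^{l_i}/r_i,\qquad0\le i<s,$$
are then independent. By Lemma 1.2 they satisfy the hypothesis of Corollary 3.2, and $\tau_i=r_i(\sigma_ie_{l_i}+O(R))$.

Let $\mathbf t^*$ be obtained from $\mathbf t$ by replacing each fine $t_i$ by a fixed point of its cell. Let $\Psi^*$ be the value of $\Psi$ when $\mathbf t$ is replaced by $\mathbf t^*$ and the fine $\tau_i$ by zero. Then $\Psi=\Psi^*+O(R)$. From (9.5) and (9.3),
$$\eta\cdot\Phi(y)=\Lambda\,\sigma_0\cdots\sigma_{s-1}+O(R^{1/2}), \tag{9.8}$$
where
$$\Lambda=r_0\cdots r_{s-1}\ \eta\cdot\Psi^*[e_{l_0},\dots,e_{l_{s-1}},\tau_s,\dots,\tau_m].$$
The number $\Lambda$ is determined by the conditioning, and $|\Lambda|\le CR^{-1/2}$.

Put $\rho=R^{1/(10h)}$, so that $\rho\ge(R')^{1/4}$. Call the conditioning *good* if
$$|G(\mathbf t^*,\mathbf u)|\ge(R')^{1/2}\quad\text{and}\quad|\tau_i^{l_i}|\ge\rho r_i\ \text{ for }s\le i\le m.$$
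We have $G(\mathbf t^*,\mathbf u)=G(\mathbf t,\mathbf u)+O(R)$. So by (9.7) and Lemma 1.2(b), the bad cases have measure at most $CA\lambda^{-c}$.

In a good case, Lemma 1.2(a) gives $\tau_i=\tau_i^{l_i}\big(e_{l_i}+O((R')^{3/4})\big)$ for $s\le i\le m$. By (9.6),
$$\Lambda=|\eta|\,r_0\cdots r_{s-1}\,\tau_s^{l_s}\cdots\tau_m^{l_m}\Big((-1)^mG(\mathbf t^*,\mathbf u)+O\big((R')^{3/4}\big)\Big).$$
Consequently
$$|\Lambda|\ge\tfrac14\lambda\delta\,\rho^h(R')^{1/2}\ge\tfrac14R^{-2/5+1/10+1/20}=\tfrac14R^{-1/4}.$$
By (9.8) and Corollary 3.2, the conditional expectation of $e^{i\eta\cdot\Phi(y)}$ is $O(R^c)$. This proves the bound for $\mathfrak s$, hence (9.4) and the proposition. □

## 10. The smoothing property

The operator $T$ is bounded on every $H^m$, $m\in\mathbb R$, with norm at most $C_m\|\nu\|$. Interpolating halfway with such a bound, we see that a gain of $\varepsilon$ derivatives on one Sobolev space implies a gain of $\varepsilon/2$ on every Sobolev space.

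*Proof of Theorem* 7.1. Take $\chi$ as in Proposition 9.1, equal to one near $x_0$. Choose $U$ so small that $|t|\le a$ and $\chi(\gamma_t(x))=1$ on $U$. Then $T=T\chi$, and we may restrict $\nu$ to $|t|\le a$.

On a cube of side $2\pi$ centered at $x_0$, expand
$$K(x,t)\,|\det D\gamma_t(x)|^{-1/2}=\sum_{\xi\in\mathbb Z^n}e^{i\xi\cdot x}w_\xi(t),\qquad\sum_\xi\sup|w_\xi|<\infty .$$
Apply Proposition 9.1 with $\mu=|\nu|$ to each term. This gives $\|Tp(D/\lambda)\|\le CA\lambda^{-\varepsilon}$. Summing over a partition of unity in the cones and over dyadic $\lambda$, we find that $T$ maps $H^{-\varepsilon/2}$ to $L^2$ with norm at most $CA$. The remark above completes the proof. □

*Proof of Theorem* 7.2. If $(\mathcal C)$ fails, take $b=1$. By [8, Theorem 8.11], $T$ then maps $L^2$ to no space $H^\varepsilon$ with $\varepsilon>0$, for $V$ small and $K$ as stated.

Otherwise let $\phi$ and $g$ be given by Proposition 6.1, and put
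$$b(t)=2+\sum_{i\ge1}i^{-2}\cos(2^ig(t)).$$
Let $f_j=\chi\,e^{\sqrt{-1}\,2^j\phi}$, where $\chi=1$ on $\gamma(V)$ and $d\phi\ne0$ on $\operatorname{supp}\chi$. Then $\|f_j\|_{H^{-\varepsilon}}\le C2^{-j\varepsilon}$ for $0<\varepsilon\le1$.

Since $g$ is analytic and nonconstant, van der Corput's lemma gives $\int K(x,t)e^{i\lambda g(t)}dt=O(|\lambda|^{-c})$. Hence by (6.1),
$$|Tf_j(x)|=\frac1{2j^2}\int K(x,t)\,dt+O(2^{-cj}).$$
So $T$ does not map $H^{-\varepsilon}$ to $L^2$. In both cases the interpolation remark excludes a gain on any Sobolev space. □

## 11. Maximal and singular operators

*Proof of Theorem* 7.3. We follow the bootstrap argument of Nagel, Stein and Wainger [16]; see also [10].

Let $P(\lambda)=\varphi(D/\lambda)$, where $\varphi$ is smooth, equals one on $|\eta|\le1$, and vanishes for $|\eta|\ge2$. The dilated measures are $(\kappa,Ar_j^{-\kappa})$-diffuse. So if $L_j$ is any one of $A_j$, $A_j^*$, $T_j$, Theorem 7.1 gives
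$$\|L_j(I-P(\lambda))\|_{2\to2}\le Cr_j^{-\kappa}\lambda^{-\varepsilon}.$$
Fix $N\ge\max(1,2/\varepsilon)$. Interpolation with the trivial $L^1$ and $L^\infty$ bounds yields
$$\|L_j(I-P(r_j^{-N}))\|_{p\to p}\le Cr_j^{c_p},\qquad c_p>0. \tag{11.1}$$
By (7.1), $\sum_jr_j^c<\infty$ for every $c>0$. Put
$$\Delta_j=P(r_j^{-N})-P(r_j^{-1/2}),\qquad\widetilde\Delta_j=P(r_j^{-2N})-P(r_j^{-1/4}).$$
Again by (7.1), the symbols in each family have supports of bounded overlap. Thus $\sum\pm\Delta_j$ and $\sum\pm\widetilde\Delta_j$ are Mikhlin multipliers, uniformly in the signs. Both families therefore have square functions bounded on $L^p$, $1<p<\infty$.

Let $1<p\le2$. Restrict $j$ to a finite set, and let $\mathcal N<\infty$ be the $L^p$ norm of the maximal operator. The map $(g_j)\mapsto(A_jg_j)$ is bounded on $L^p(\ell^p)$. By positivity its norm on $L^p(\ell^\infty)$ is at most $\mathcal N$. Hence
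$$\Big\|\Big(\sum|A_jg_j|^2\Big)^{1/2}\Big\|_p\le C\mathcal N^{1-p/2}\Big\|\Big(\sum|g_j|^2\Big)^{1/2}\Big\|_p. \tag{11.2}$$
Since $\gamma(x,r_jt)=x+O(r_j)$, the functions $A_jP(r_j^{-1/2})f$ are dominated by the Hardy–Littlewood maximal function of $f$. Together with (11.1), and with (11.2) for $g_j=\Delta_jf$, this gives
$$\mathcal N\le C+C\mathcal N^{1-p/2}.$$
So $\mathcal N$ is bounded independently of the finite set. Interpolation with $L^\infty$ covers $p>2$. The almost everywhere convergence follows by density of the continuous functions.

The same argument bounds $\sup_j|A_j^*f|$. Since $|A_jg|^2\le CA_j|g|^2$, duality now extends the vector-valued inequality (11.2) to $2<p<\infty$.

We turn to $T_j$. The cancellation of $\nu_j$ gives $\|T_jP(r_j^{-1/2})\|_{p\to p}\le Cr_j^{1/2}$. The operators $T_j$ and $T_j^*$ are uniformly bounded on every $W^{1,p}$. Comparing frequencies, we get
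$$\|(I-P(r_j^{-2N}))T_j\Delta_j\|_{p\to p}\le Cr_j^N,\qquad\|P(r_j^{-1/4})T_j\Delta_j\|_{p\to p}\le Cr_j^{1/4}.$$
With (11.1), this shows that $\sum T_j$ differs from $\sum\widetilde\Delta_jT_j\Delta_j$ by a series that converges in norm. The latter sum is bounded on $L^p$ by the two square function estimates, the inequality $|T_jg|\le A_j|g|$, and the vector-valued bound for $A_j$. □

*Proof of Theorem* 7.4. The construction is a variant of the sweeping-out argument for lacunary sequences [1]. Write $\|\cdot\|$ for the distance to $\mathbb Z$.

Let $L\ge2$, and let $N_1,\dots,N_L$ be large numbers with
$$N_i\ge LN_{i+1},\qquad N_1\le N_L^{5/4}. \tag{11.3}$$
Put
$$\mathcal E=\{t:\|N_it-i/L\|\le1/L\ \text{ for }1\le i\le L\}.$$
Imposing these conditions one at a time, from $i=L$ down to $i=1$, we see that every closed interval of length at least $2/N_L$ contains a closed subinterval of $\mathcal E$ of length $\ell=2/(LN_1)$. When $N_L$ is large, $\ell\ge N_L^{-3/2}$.

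Suppose that $\mu'$ is a probability measure on a finite union of closed intervals, with density at most $D$. Cut those intervals into pieces of length between $2/N_L$ and $4/N_L$. In each piece, spread its mass uniformly over such a subinterval of $\mathcal E$. Considering $|J|\ge\ell$ and $|J|<\ell$ separately, we find that the new measure $\mu''$ satisfies
$$\mu''(J)\le\mu'(J)+8DN_L^{-1/4}|J|^{1/2}$$
for every interval $J$.

Start from the uniform measure on a short interval, and repeat this operation for $L=2,3,\dots$. Each time take $N_L$ so large that $8DN_L^{-1/4}\le2^{-L}$. A weak limit $\mu$ is diffuse with exponent $1/2$, and is supported in all the sets $\mathcal E$ that were used.

It remains to choose the $N_i$. Take coordinates in which $\gamma_t(x)=x+te_1+O(t^2)$. Since (7.1) fails and $r_{j+1}\le r_j/2$, for each $L$ there are arbitrarily small $r$ such that $[r^{11/10},r]$ contains terms $\rho_1,\dots,\rho_L$ of the sequence with $\rho_i\ge L\rho_{i+1}$. Put $\Lambda=r^{-3/2}$ and $N_i=\Lambda\rho_i$. Then (11.3) holds.

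Let $f$ be the indicator function of $\{\|\Lambda x_1\|\le3/L\}$ in a fixed ball about $x_0$, so that $\|f\|_p^p\le C/L$. For $x$ near $x_0$, choose $i$ with $\|\Lambda x_1+i/L\|\le1/L$. Since $\Lambda\rho_i^2\le r^{1/2}$, we have $f(\gamma(x,\rho_it))=1$ for all $t\in\operatorname{supp}\mu$, once $r$ is small. Thus $\sup_jA_jf\ge\psi$ on a fixed neighborhood of $x_0$. Let $L\to\infty$.

If $\gamma_t(x)=x+t$ there is no error term. We may then use any $L$ terms with $\rho_i\ge L\rho_{i+1}$, and take $\Lambda$ as large as we please. □

## 12. Complements and remarks

(1) Theorem 7.1 can be iterated, because its gain does not depend on $\sigma$.

**Corollary 12.1.** *Assume $(\mathcal D)$. Given $\kappa$ and an integer $d\ge0$, there are $N$ and $a>0$ such that the following hold for $|x-x_0|<a$.*

(a) *If $t_1,\dots,t_N$ are independent, with a common $(\kappa,A)$-diffuse law supported in $|t|\le a$, then $\gamma_{t_N}\cdots\gamma_{t_1}(x)$ has a $C^d$ density.*

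(b) *If $E\subset\{|t|\le a\}$ is a Borel set of Hausdorff dimension greater than $k-1+\kappa$, then $\{\gamma_{t_N}\cdots\gamma_{t_1}(x):t_i\in E\}$ has nonempty interior.*

*Proof.* Fix $K\in C_0^\infty(U)$ equal to one near $(x_0,0)$. Choose $\sigma>d+n/2$, and then $N$ with $N\varepsilon-\sigma>n/2$. Take $a$ so small that $K=1$ along all the orbits in question. Then
$$|\mathbb E f(\gamma_{t_N}\cdots\gamma_{t_1}x)|=|T^Nf(x)|\le C\|f\|_{H^{-\sigma}}.$$
So the law belongs to $H^\sigma\subset C^d$, which is (a). For (b), Frostman's lemma supplies a diffuse probability measure on a compact subset of $E$, and (a) applies to it. □

Part (b) fails in the situation of Proposition 6.1. Erdős and Volkmann [11] constructed proper Borel subgroups $\Gamma\subset\mathbb R$ of dimension arbitrarily close to one. For $E=g^{-1}(\Gamma)$, the function $\phi$ maps the orbit of $x$ into $\phi(x)+\Gamma$, which has no interior.

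(2) There is a global consequence. We say that a family satisfies $(\mathcal D)$ everywhere if, for every $t_0$, the family $t\mapsto\gamma_{t_0+t}\gamma_{t_0}^{-1}$ satisfies $(\mathcal D)$ at every point.

**Corollary 12.2.** *Let $\gamma_t$, $t\in[-1,1]$, be a smooth family of volume-preserving diffeomorphisms of a closed connected manifold, satisfying $(\mathcal D)$ everywhere. For every diffuse probability measure $\mu$, the operator $Tf=\int f\circ\gamma_t\,d\mu(t)$ is compact on $L^2$, and has norm less than one on functions of mean zero.*

*Proof.* By Theorem 7.1 and a partition of unity in $(x,t)$, the operator is smoothing, hence compact. If the norm in question were one, it would be attained at some $f\neq0$ of mean zero. Then $f=T^*Tf$, so $f$ is smooth. By strict convexity of the norm, $f\circ\gamma_t$ is the same function for all $t\in\operatorname{supp}\mu$.

This support has no isolated points. Hence $Y_tf$ vanishes to infinite order at any $t_0\in\operatorname{supp}\mu$. The Lie algebra attached to $t_0$ therefore annihilates $f$. So $f$ is constant, a contradiction. □

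(3) The threshold $k-1$ for general Frostman measures cannot be lowered under $(\mathcal D)$ alone: $\gamma$ may depend only on $t^1$, and the measure may live on $\{t^1=0\}$. We do not know whether, for $k\ge2$, condition (1.1) can be replaced by power decay of the mass near analytic hypersurfaces. The proof would then require a version of Theorem 3.1 for general multilinear forms on $\mathbb R^k$. The exponent $\varepsilon$ obtained here is very small, and we make no claim about its best value.
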